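\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Id}{Id}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\cA{\mathcal A}
\def\al{\alpha}

\title{H\"older and Almost H\"older Symbolic Extensions on Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A symbolic extension encodes the orbits of a map by sequences over a finite alphabet. We determine how quickly the symbols can locate the point that they encode. Let $f$ be a $C^r$ surjection of a closed manifold, with $r>1$. If $\phi$ is non-decreasing and $\sum \phi(n)/n^2<\infty$, then $f$ has a symbolic extension in which the symbols in $[-n,n]$ determine the point to within $e^{-\phi(n)}$, and which also satisfies the Downarowicz--Newhouse entropy bound. The convergence condition is necessary even for a rotation of the circle. Moreover, $f$ is a H\"older factor of a subshift if and only if every tangent vector changes its length exponentially during every long interval of time. For rational maps, this property is equivalent to the topological Collet--Eckmann condition.
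\end{abstract}

\tableofcontents

\section{Introduction}

A symbolic extension of a continuous surjection $f$ of a compact metric space is a subshift $Y$ over a finite alphabet together with a factor map $\pi$ from $Y$ onto the space. Boyle and Downarowicz \cite{BD,D} showed that the existence and the entropy of such extensions are governed by a transfinite sequence of functions on the invariant measures. McGoff \cite{McG} proved that, for continuous maps of any compact manifold, this sequence can stabilize at any countable ordinal. Much of the subject has been devoted to the constraints imposed by smoothness. A $C^\infty$ map has a symbolic extension that adds no entropy \cite{Buz97,BFF}, while a $C^1$ map may have no symbolic extension at all \cite{DN}. Downarowicz and Newhouse \cite{DN} conjectured that intermediate smoothness suffices, with a bound on the entropy. This was proved for interval maps in \cite{DM}, for surfaces in \cite{Bur11,Bur12}, and for diffeomorphisms in dimension three in \cite{BL}. In all dimensions it was proved recently by Luo and Yang \cite{LY} for $1<r\le 2$ and by Tang and Li \cite{TL} for $1<r<\infty$: every $C^r$ map has a symbolic extension whose invariant measures $\nu$ satisfy
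\begin{equation}\label{DNbound}
h(\nu)\le h(\pi\nu)+\frac{\Sigma^+(\pi\nu)}{r-1}.
\end{equation}
Here $\Sigma^+$ is the integrated sum of the positive Lyapunov exponents. The coefficient $1/(r-1)$ is sharp (see \cite{TL}).

Entropy measures how much information must be written per unit of time. An encoding has a second cost, namely how many symbols must be read in order to recover the point. It is measured by the modulus
\[
\omega_\pi(n)=\sup\{d(\pi y,\pi y') : y,y'\in Y \text{ and } y_i=y'_i \text{ for } |i|\le n\}.
\]
For the coding of a hyperbolic set by a Markov partition, $\omega_\pi$ decays exponentially, that is, $\pi$ is H\"older. This fact is what allows the thermodynamic formalism to be transferred from the subshift to the manifold \cite{Bow}. The general extensions above are obtained from the criterion of \cite{BD}, and they come with no estimate on $\omega_\pi$. Our aim is to find the best modulus that smoothness guarantees, and to identify the maps for which the coding can be H\"older.

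Let $f$ be a $C^r$ surjection of a closed manifold, where $1<r\le\infty$. Our first main result, Theorem \ref{ModThm}, states that for every non-decreasing function $\phi$ with
\begin{equation}\label{summable}
\sum_{n\ge1}\frac{\phi(n)}{n^2}<\infty,
\end{equation}
the map $f$ has a symbolic extension that satisfies both $\omega_\pi(n)\le e^{-\phi(n)}$ and (\ref{DNbound}). Thus every such map, in every dimension, admits the modulus $\exp(-n/\log^{1+\epsilon}n)$ for large $n$. Theorem \ref{SharpThm} shows that (\ref{summable}) is also necessary for a large class of maps, which includes rotations, non-hyperbolic toral automorphisms and time-one maps of non-singular flows. For these maps no finite alphabet achieves $\exp(-n/\log n)$.

Our second main result, Theorem \ref{HolderThm}, states that $f$ has a H\"older symbolic extension if and only if it has \emph{no slow vectors}. This means that there is $\chi>0$ such that, for all large $n$ and all non-zero tangent vectors $v$,
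\begin{equation}\label{noSlow}
\max_{0\le i\le n}|Df^iv|>e^{\chi n}\min_{0\le i\le n}|Df^iv|.
\end{equation}
Condition (\ref{noSlow}) involves no invariant splitting, and it allows critical points. It follows from the theorem that the condition passes to H\"older factors. We also show that for rational maps it is the topological Collet--Eckmann condition of \cite{PRS}, and that the diffeomorphisms satisfying it $C^1$-robustly are those with Axiom A and no cycles.

The closest earlier results on H\"older codings concern countable alphabets. Sarig \cite{Sar} coded a large non-compact part of a surface diffeomorphism by a countable Markov shift, with a H\"older map. Buzzi \cite{Buz20} showed that such a coding of all hyperbolic measures of saddle type forces their exponents to stay away from zero. In another direction, a diffeomorphism that is H\"older conjugate to an Anosov diffeomorphism has periodic exponents bounded away from zero \cite{COP}, although it need not be Anosov \cite{Gog}.

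We build the codes directly, without entropy structures or transfinite induction. An orbit is described to higher and higher precision, and each improvement is written close to the time that it concerns. The cost of an improvement is controlled by the small singular values of the linearized orbit equation. The use of these singular values in this subject, and the determinant bound on their number, are due to Luo and Yang \cite{LY}; a similar bound is familiar in spectral theory from the Thouless formula \cite{CS}. Tang and Li \cite{TL} combined this idea with Yomdin's polynomial approximation. Our Proposition \ref{RefineProp} is a variant of their Proposition 2.3, with a different proof. The hierarchical coding is a quantitative relative of the construction in \cite{BD}. The existence of extensions satisfying (\ref{DNbound}) is not new; the modulus, its optimality and the H\"older criterion are.

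Section \ref{Background} fixes notation, and Section \ref{Operator} treats the linearized orbit operator. Section \ref{Packing} shows how to store a hierarchy of words in one sequence over a finite alphabet. Section \ref{Refining} estimates the cost of one improvement in precision. Section \ref{Slow} deals with slow vectors and with lower bounds on the modulus. The main theorems and their corollaries are stated and proved in Section \ref{Main}.

\section{Background}\label{Background}

Logarithms are natural unless a base is shown. An \emph{interval of integers}, or just an interval, is a finite set $I$ of consecutive integers, and its elements are called sites. We write $I^+=I\cup\{\max I+1\}$ and $I^-=I\cup\{\min I-1\}$.

\subsection{Symbolic extensions}

\begin{defn}
Let $f$ be a continuous surjection of a compact metric space $X$. A \textbf{symbolic extension} of $f$ is a subshift $(Y,\sigma)$ of $\cA^{\Z}$, with $\cA$ finite, and a continuous surjection $\pi:Y\to X$ with $\pi\circ\sigma=f\circ\pi$. It is \textbf{H\"older} if $\omega_\pi(n)\le Ce^{-cn}$ for some $C,c>0$. An extension is \textbf{principal} if every invariant measure has the same entropy as its image.
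\end{defn}

\begin{fact}[\cite{BD}]\label{PrincFact}
Every homeomorphism of a compact metric space with finite topological entropy has a principal extension that is a homeomorphism of a zero-dimensional compact metric space.
\end{fact}

\subsection{Smooth maps}

\begin{notation}
Throughout, $M$ is a closed smooth manifold and $f:M\to M$ is a $C^r$ surjection, with $1<r\le\infty$. For non-integer $r$, the derivative of order $\lfloor r\rfloor$ is assumed H\"older with exponent $r-\lfloor r\rfloor$. We put $\al=\min(1,r-1)$. An \textbf{orbit segment} on an interval $I$ is a sequence $(x_i)_{i\in I}$ in $M$ with $x_{i+1}=f(x_i)$, and a \textbf{full orbit} is such a sequence indexed by $\Z$. The letter $C$ denotes constants that may change from line to line.
\end{notation}

We embed $M$ smoothly in some $\R^D$ and use the Euclidean distance and norms. These are comparable to those of any Riemannian metric, and our results do not depend on the choice. Fix a compactly supported $C^r$ map $F:\R^D\to\R^D$ which, near $M$, is the nearest point projection to $M$ followed by $f$. Then $DF$ is $\al$-H\"older. For $x$ in $M$, the map $DF(x)$ is the orthogonal projection to $T_xM$ followed by $Df(x)$.

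For an invariant measure $\mu$, Oseledets' theorem gives
\begin{equation}\label{SigmaDef}
\Sigma^+(\mu)=\lim_{q\to\infty}\frac1q\int g_q\,d\mu,\qquad\text{where } g_q(x)=\log\max_{l\ge0}\|\wedge^lDf^q(x)\|\ge0 .
\end{equation}

\begin{defn}
The map $f$ \textbf{has no slow vectors} if there is $\chi>0$ such that, for all sufficiently large $n$, inequality (\ref{noSlow}) holds for every non-zero $v$ in $TM$.
\end{defn}

\subsection{A covering lemma}

The next lemma is a form of Yomdin's quantitative transversality estimates \cite{YC}.

\begin{lem}\label{CoverLemma}
Given $d_1\le d_2$ and $s$, there is $C$ with the following property. Let $P:\R^{d_1}\to\R^{d_2}$ be a polynomial of degree at most $s$, let $0\le p\le d_1$, and let $\epsilon,\lambda,\delta,\delta'$ be positive numbers with $\epsilon/\lambda\le\delta'\le\delta$. Let $A$ be the set of $e$ such that $|e|\le\delta$, $|P(e)|\le\epsilon$, and $DP(e)$ has at most $p$ singular values in $[0,\lambda]$. Then $A$ is covered by at most $C(\delta/\delta')^p$ balls of radius $\delta'$.
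\end{lem}
\begin{proof}
All bounds below depend only on $d_1$, $d_2$ and $s$. Every $p$-dimensional subspace of $\R^{d_1}$ is uniformly transverse to some coordinate subspace $V$ of dimension $d_1-p$. Apply this to the span of the $p$ least expanded singular vectors of $DP(e)$. It follows that, for some $c>0$, the set $A$ lies in the union over such $V$ of the sets
\[
A_V=\{e: |e|\le\delta,\ |P(e)|\le\epsilon,\ |DP(e)v|\ge c\lambda|v|\text{ for all } v\in V\}.
\]
Fix $V$. The slices $A_V\cap(e'+V)$, with $e'$ in $V^\perp$, form a semialgebraic family, whose parameters are $e'$, $\delta$, $\epsilon$, $\lambda$ and the coefficients of $P$. By cylindrical decomposition \cite{BCR}, each slice is a union of boundedly many cells, and a point can be selected in each cell semialgebraically in the parameters. Moreover, any two points of a cell are joined in that cell by a semialgebraic path of bounded complexity.

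Along such a path, each coordinate of $P$ has boundedly many intervals of monotonicity, so the image of the path under $P$ has length at most $C\epsilon$. The path is parallel to $V$, so its own length is at most $C\epsilon/\lambda\le C\delta'$. Hence $A_V$ lies within $C\delta'$ of the set of selected points. That set is semialgebraic of bounded complexity and has dimension at most $p$. It is therefore covered by $C(\delta/\delta')^p$ balls of radius $\delta'$ \cite[Chapter 5]{YC}, and the lemma follows.
\end{proof}

\section{The linearized orbit operator}\label{Operator}

For a sequence $u=(u_i)$ in $\R^D$, let $|u|$ be its $\ell^2$ norm and let $\|u\|_\infty=\sup_i|u_i|$. We write $\ell^2(I)$ for the space of sequences supported on $I$, and $\Pi_I$ for the projection onto it.

\begin{defn}
For a sequence $x$ in $\R^D$, let $(L_xu)_i=u_i-DF(x_{i-1})u_{i-1}$. Let $L_{x,I}:\ell^2(I)\to\ell^2(I^+)$ be the restriction of $L_x$; it depends only on $x|_I$. For $t\ge 0$, let $N(x,I,t)$ be the number of singular values of $L_{x,I}$ that are at most $e^{-t}$. For $0\le t\le\infty$, put
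\[
\Psi(x,I,t)=\tfrac12\log\det\bigl(L_{x,I}^*L_{x,I}+e^{-2t}\Id\bigr).
\]
\end{defn}

The operators $L_x$ are uniformly bounded. The square matrix $U=\Pi_IL_{x,I}$ is triangular, with determinant $1$.

\begin{lem}\label{PsiLemma}
There is a constant $C_1$ such that the following hold.
\begin{enumerate}
\item We have $0\le\Psi(x,I,t)\le C_1|I|$, and $\Psi$ is continuous in $x$ and non-increasing in $t$.
\item If $I$ is the disjoint union of intervals $I_l$, then $\Psi(x,I,t)\le\sum_l\Psi(x,I_l,t)$.
\item If $t\le t'$, then $\Psi(x,I,t)-\Psi(x,I,t')\ge(t'-t-1)N(x,I,t')$.
\item If the intervals $J_l\subset I$ are disjoint and pairwise non-adjacent, then $\sum_lN(x,J_l,t)\le N(x,I,t)$. Adding one site to $I$ increases $N(x,I,t)$ by at most $D$.
\end{enumerate}
\end{lem}
\begin{proof}
The lower bound in (1) holds because $L_{x,I}^*L_{x,I}\ge U^*U$, and the rest of (1) is clear. Part (2) is Fischer's inequality, which bounds the determinant of a positive definite matrix by the product of the determinants of its diagonal blocks. In (3), every singular value contributes a non-negative amount to the difference, and one that is at most $e^{-t'}$ contributes at least $t'-t-\frac12\log2$. For (4), recall that $N(x,I,t)$ is the largest dimension of a subspace of $\ell^2(I)$ on which $|L_xu|\le e^{-t}|u|$, and note that the intervals $J_l^+$ are disjoint.
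\end{proof}

\begin{lem}\label{ThoulessLemma}
For every invariant measure $\mu$ we have
\[
\limsup_{n\to\infty}\frac1n\int\Psi\bigl((f^ix)_{i},[0,n),\infty\bigr)\,d\mu(x)\le\Sigma^+(\mu).
\]
\end{lem}
\begin{proof}
Let $A_i=DF(f^ix)$ and $I=[0,n)$. The matrix $L_{x,I}$ consists of $U$ and one more block row $R$, where $Ru=-A_{n-1}u_{n-1}$. Hence $\det L_{x,I}^*L_{x,I}=\det(\Id+W^*W)$, where $W=RU^{-1}$ is given by $Wu=-\sum_iA_{n-1}\cdots A_iu_i$. This determinant is the sum of the squares of all minors of $W$, including the empty one, and there are at most $Cn^D$ of them.

Consider a minor whose columns belong to the sites $i_1\le\dots\le i_p$, where $p\le D$, and put $i_{p+1}=n$. Forming the exterior product of the columns one at a time, we bound the modulus of the minor by
\[
\prod_{l=1}^p\bigl\|\wedge^l(A_{i_{l+1}-1}\cdots A_{i_l})\bigr\|.
\]
Fix $q$, and cut each of these products of matrices at the multiples of $q$. The logarithm of the bound is then at most $\sum_{0\le j<n/q}g_q(f^{jq}x)+Cq$. So the limit superior in the statement is at most $\frac1q\int g_q\,d\mu$, and (\ref{SigmaDef}) finishes the proof.
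\end{proof}

\begin{defn}
Let $x$ be a full orbit. An interval $J$ is a $t$-\textbf{peak} if $|L_xu|\le e^{-t}|u|$ for some non-zero $u$ in $\ell^2(J)$. It is a $t$-\textbf{valley} if $|L_x^*u|\le e^{-t}|u|$ for some non-zero $u$ in $\ell^2(J)$. Let $m(x,I,t)$ be the largest number of disjoint subintervals of $I$ each of which is a $t$-peak or a $t$-valley.
\end{defn}

The function $m(x,I,t)$ is non-increasing in $t$. By duality, if $J$ is not a $t$-valley, then $\Pi_JL_x$ has a right inverse
\begin{equation}\label{RightInv}
Q:\ell^2(J)\to\ell^2(J^-)\qquad\text{with }\|Q\|\le e^t .
\end{equation}

\begin{lem}\label{PeakLemma}
There is a constant $C_2$ such that $\int_0^\infty m(x,I,t)\,dt\le C_2|I|$ for all $x$ and $I$.
\end{lem}
\begin{proof}
Among $m$ disjoint peaks and valleys, we can find at least $m/4$ that are of the same kind and pairwise non-adjacent. The corresponding vectors $u$ have disjoint supports, and so do their images under $L_x$ (for peaks) or $L_x^*$ (for valleys). Since $U$ and $U^*$ have the same singular values $s_j$, at least $m/4$ of these are at most $e^{-t}$. The product of the $s_j$ is $1$, so
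\[
\int_0^\infty m(x,I,t)\,dt\le4\sum_j\log^+(1/s_j)=4\sum_j\log^+s_j\le C_2|I|.\qedhere
\]
\end{proof}

\section{Packing words into a subshift}\label{Packing}

Let $\Omega$ be the period-doubling subshift, generated by the substitution $0\mapsto01$, $1\mapsto00$. It has zero entropy. For each power of two $n$, a point of $\Omega$ determines a partition of $\Z$ into intervals of length $n$, by desubstitution. These partitions are nested and shift-equivariant, and any $2n$ consecutive symbols of the point determine the partition of length $n$.

\begin{notation}
Apply Fact \ref{PrincFact} to the natural extension of $f$, and let $(Z,S)$ be the product of the resulting system with $\Omega$. Each $z$ in $Z$ determines a full orbit $x(z)$, continuously and equivariantly. The space $Z$ is zero-dimensional, and $z\mapsto x_0(z)$ is a principal extension of $f$.

Let $1=n_0\le n_1\le\cdots$ be powers of two with $\sum_kn_k^{-1/2}<\infty$. The intervals of length $n_k$ in the partition given by the $\Omega$-coordinate of $z$ are the $k$-\textbf{blocks} of $z$. The one containing $0$ is $B_k(z)$. A \textbf{rule of level} $k$ assigns an object $w(z,B)$ to each $z$ and each of its $k$-blocks $B$, in such a way that $w(Sz,B-1)=w(z,B)$. Such a rule may be prescribed freely for $B=[0,n_k)$, on the clopen set of those $z$ for which this is a $k$-block. We call the rule \textbf{continuous} if it is continuous there; for a rule whose values are words, this means locally constant. The \textbf{cost} of a binary word $w$ is $\cost(w)=(\log2)\,\mathrm{length}(w)$.
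\end{notation}

In the next proposition, one should think of $c_k$ as space reserved for the words of levels above $k$.

\begin{prop}\label{PackProp}
For $k\ge0$, let $w_k$ and $c_k$ be rules of level $k$ whose values are binary words and non-negative numbers, respectively. Suppose that $\cost(w_0)$ and $c_0$ are bounded. Suppose also that, for $k\ge1$ and each $k$-block $B$ of each $z$,
\begin{equation}\label{Budget}
\cost(w_k(z,B))+c_k(z,B)\le\sum_{B'\subset B}c_{k-1}(z,B'),
\end{equation}
where $B'$ runs over $(k-1)$-blocks. Then there are a finite alphabet $\cA$ and an equivariant map $y:Z\to\cA^\Z$ with the following properties.
\begin{enumerate}
\item The restriction of $y(z)$ to $[-n_k,n_k]$ determines $B_k(z)$, and it determines $w_j(z,B')$ for all $j\le k$ and all $j$-blocks $B'\subset B_k(z)$.
\item Suppose that $\epsilon(n)\to0$, and that $|x_0(z)-x_0(z')|\le\epsilon(n)$ whenever $y(z)$ and $y(z')$ agree on $[-n,n]$. Then the closure $Y$ of $y(Z)$ is a symbolic extension of $f$, with $\omega_\pi(n)\le\epsilon(n)$.
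\item Suppose in addition that all the rules are continuous. Then for each invariant measure $\nu$ on $Y$ there is an invariant measure $\zeta$ on $Z$ that projects to $\pi\nu$ and satisfies
\[
h(\nu)\le h(\pi\nu)+\liminf_{k\to\infty}\frac1{n_k}\int c_k(z,B_k(z))\,d\zeta(z).
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $s_k=\sum_{j>k}n_j^{-1/2}$ and let $K$ be large. Choose integer-valued rules $q_k$ with
\[
0\le q_k-\bigl(c_k/\log2+Ks_kn_k\bigr)\le2 .
\]
If $c_k$ is continuous, then we take $q_k$ continuous, as we may because $Z$ is zero-dimensional. By (\ref{Budget}),
\[
\mathrm{length}(w_k(z,B))+q_k(z,B)+K\sqrt{n_k}-2\le\sum_{B'\subset B}q_{k-1}(z,B').
\]
Induction on (\ref{Budget}) shows that $\mathrm{length}(w_k)$ and $q_k$ are at most $CKn_k$. So these two integers can be written in a self-delimiting binary \emph{header} of length at most $C\log(CKn_k)$. We fix $K$ so large that this length is at most $K\sqrt{n_k}-2$ for all $k$.

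Give every site the same finite number of binary slots, enough for the header of level $0$, the word $w_0$, and $q_0$ further bits. Order the slots from left to right, and declare all of them open. At stage $k=0,1,2,\dots$, do the following in each $k$-block $B$:
\begin{itemize}
\item write the header and then $w_k(z,B)$ in the first open slots of $B$, and close these slots;
\item leave the next $q_k(z,B)$ open slots open;
\item write $0$ in the remaining open slots of $B$, and close them.
\end{itemize}
The inequality above shows that there is always enough room. Slots that are never closed receive $0$. Let $y(z)_i$ consist of the contents of the slots at $i$ and the $i$-th symbol of the $\Omega$-coordinate of $z$.

The symbols of $\Omega$ in $[-n_k,n_k]$ determine $B_k(z)$. Reading the headers, one can then replay the stages $0,\dots,k$ inside $B_k(z)$. This proves (1).

Under the hypothesis of (2), the map $y(z)\mapsto x_0(z)$ is well defined, uniformly continuous, equivariant and onto $M$. It extends to the required map $\pi$ on $Y$.

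For (3), let $\hat Y\subset Z\times Y$ be the closure of the graph of $y$. It projects onto $Y$, and $\pi(y)=x_0(z)$ for all $(z,y)$ in $\hat Y$. Lift $\nu$ to an invariant measure $\hat\nu$ on $\hat Y$, and let $\zeta$ be its marginal on $Z$. Then $\zeta$ projects to $\pi\nu$, so $h(\zeta)=h(\pi\nu)$. Fix $k$. The positions and contents of the slots closed in stages $0,\dots,k$ depend continuously on $z$. Hence, for $(z,y)$ in $\hat Y$, the point $z$ determines $y$ apart from $q_k(z,B)$ specified bits in each $k$-block $B$. It follows that
\[
h(\nu)\le h(\hat\nu)=h(\zeta)+\lim_{n}\frac1nH_{\hat\nu}\bigl(y|_{[0,n)}\,\big|\,z\bigr)\le h(\pi\nu)+\frac{\log2}{n_k}\int q_k(z,B_k(z))\,d\zeta .
\]
Since $(q_k\log2-c_k)/n_k$ tends to $0$ uniformly, (3) follows.
\end{proof}

\section{Refining an approximate orbit}\label{Refining}

Suppose that an orbit segment is known to within $e^{-T}$. We show that the cost of improving this precision is paid for by a decrease in $\Psi$, up to a boundary term of order $T$.

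\begin{prop}\label{RefineProp}
Let $0<\rho<r-1$ and $\eta>0$. There are $\theta,\gamma$ in $(0,1)$ and $C_*,T_*\ge1$ such that the following holds whenever $T\ge T_*$, $T'=(1+\theta)T$, and $I$ is an interval with $|I|\le T^2$. There is a map $(a,w)\mapsto a'(a,w)$, where $a,a'\in(\R^D)^I$ and $w$ is a binary word, such that each orbit segment $x$ on $I$ with $\|x-a\|_\infty<e^{-T}$ admits a word $w$ with $\|x-a'(a,w)\|_\infty<e^{-T'}$ and
\begin{multline}\label{CostBound}
\cost(w)<\frac1\rho\bigl(\Psi(x,I,\rho T)-\Psi(x,I,\rho T')\bigr)\\
+\eta\bigl(\Psi(x,I,\gamma T)-\Psi(x,I,\gamma T')\bigr)+C_*T .
\end{multline}
\end{prop}
\begin{proof}
If $r=\infty$, then we replace $r$ by a finite number larger than $\rho+2$. Choose $\theta,\beta$ in $(0,1)$ with
\begin{equation}\label{Params}
(1+\rho)(1+\theta)<r-2\beta .
\end{equation}
A number $b\ge1$, depending only on $r$, will appear in Step 2. Choose $\gamma>0$ smaller than $\rho$, $\al/8$ and $\beta/(2b)$. Then choose an integer $K>2(Dr+2)/(\eta\gamma\theta)$. All the estimates below hold when $T$ is large in terms of these choices. Put $\kappa=e^{-2\gamma T}$.

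Given $a$, fix one orbit segment $x^0$ with $\|x^0-a\|_\infty<e^{-T}$; if there is none, then there is nothing to prove. Let $x$ be any orbit segment with the same property, and put $N_*=N(x,I,\gamma T')$. Since $\|L_{x,I}-L_{x^0,I}\|\le Ce^{-\al T}$, we have $N(x^0,I,2\gamma T)\le N_*$.

\smallskip\noindent\emph{Step 1: cutting the interval.}
Working from left to right and using Lemma \ref{PsiLemma} (4), choose a set of \emph{cut points} in $I$, containing both endpoints, with the following property. Each gap $J$ between consecutive cut points has $N(x^0,J,2\gamma T)\le K+D$, and each gap but the last has $N(x^0,J,2\gamma T)\ge K$. The cut points depend only on $a$, and there are at most $2+N_*/K$ of them.

The word $w$ begins by naming, for each cut point $i$, a point $a'_i$ of a fixed finite net with $|a'_i-x_i|\le e^{-rT}$. This costs at most $(Dr+1)T$ for each cut point.

\smallskip\noindent\emph{Step 2: reduction to bounded dimension.}
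Fix a non-empty gap $J$. For $u$ in $\ell^2(J)$, let $\xi$ equal $x^0+u$ on $J$ and equal $a'$ at the two adjacent cut points, and put
\[
G(u)=\bigl(\xi_i-F(\xi_{i-1})\bigr)_{i\in J^+}.
\]
The map $G$ is determined by $a$ and the part of $w$ written in Step 1, and $DG(u)=L_{x^0+u,J}$. The nonlinear part of $G$ acts on each site separately. Hence the derivatives of $G$ up to order $r$ are bounded in the $\ell^2$ norms, independently of $J$. (For non-integer $r$, such statements include the H\"older seminorm of the top derivative.) We have $|G(0)|\le Ce^{-T}$. The vector $u^*=(x-x^0)|_J$ satisfies
\[
|u^*|\le\delta:=2Te^{-T},\qquad|G(u^*)|\le Ce^{-rT}.
\]

Let $L=DG(0)$, and let $E\subset\ell^2(J)$ be the span of its singular vectors with singular value at most $\kappa$. Put $E'=L(E^\perp)$, and let $\Pi_E$ and $\Pi_{E'}$ be the orthogonal projections. Then $\dim E\le K+D$, the space $L(E)$ is orthogonal to $E'$, and $E'$ has codimension $\dim E+D$ in $\ell^2(J^+)$. The inverse of $L:E^\perp\to E'$ has norm at most $1/\kappa$.

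On the ball $|u|\le\kappa^{2/\al}$ we have $\|DG(u)-L\|\le C\kappa^2\le\kappa/4$. For $u$ and $\tilde u$ in this ball, it follows that
\begin{equation}\label{Graph}
|u-\tilde u|\le2|\Pi_E(u-\tilde u)|+2\kappa^{-1}|\Pi_{E'}(G(u)-G(\tilde u))|.
\end{equation}
Since $\gamma<\al/8$, we have $2\delta+\kappa^{-1}|G(0)|\le\frac12\kappa^{2/\al}$. So for each $e$ in $E$ with $|e|\le2\delta$, the contraction principle gives a unique $\psi(e)$ in the ball with
\[
\Pi_E\psi(e)=e,\qquad\Pi_{E'}G(\psi(e))=0 .
\]
The map $\psi$ is $2$-Lipschitz by (\ref{Graph}), and $|D\psi(e)v|\ge|v|$ for all $v$ in $E$. Differentiating the two identities repeatedly shows that the derivatives of $\psi$ and of $g=G\circ\psi$ up to order $r$ are bounded by $\kappa^{-b}$, where $b\ge1$ depends only on $r$. By the choice of $\gamma$, we have $\kappa^{-b}\le e^{\beta T}$. Note that $g$ takes its values in $(E')^\perp$, which has dimension at most $K+2D$.

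\smallskip\noindent\emph{Step 3: counting.}
Let $e^*=\Pi_Eu^*$. By (\ref{Graph}),
\begin{equation}\label{NearGraph}
|u^*-\psi(e^*)|\le Ce^{-(r-\beta)T}.
\end{equation}
Therefore $|g(e^*)|\le Ce^{-(r-\beta)T}$. Since $\al(r-\beta)\ge r-1-\beta$, we also have
\[
\|DG(\psi(e^*))-L_{x,J}\|\le Ce^{-(r-1-\beta)T}.
\]
Let $P$ be the Taylor polynomial of $g$ at $0$ of degree $\lceil r\rceil-1$. Then
\[
|P(e^*)|\le\epsilon:=e^{-(r-2\beta)T},\qquad\|DP(e^*)-Dg(e^*)\|\le e^{-(r-1-2\beta)T}.
\]
Put $\lambda=\frac12e^{-\rho T'}$. By (\ref{Params}), both errors in the derivatives are $o(\lambda)$. So if $DP(e^*)$ has norm at most $\lambda$ on a subspace $V$ of $E$, then $L_{x,J}$ has norm at most $2\lambda$ on $D\psi(e^*)V$, which has the same dimension as $V$. Thus the number $p$ of singular values of $DP(e^*)$ in $[0,\lambda]$ satisfies $p\le N(x,J,\rho T')$.

By (\ref{Params}) again, $\epsilon/\lambda\le\delta':=\frac14e^{-T'}$. Lemma \ref{CoverLemma} now shows that $e^*$ lies within $\delta'$ of one of at most $C_K(8Te^{\theta T})^p$ points. These points depend only on $P$ and $p$, and the constant $C_K$ does not depend on $T$. The word $w$ continues by naming $p$ and such a point $e$, and we put $a'=x^0+\psi(e)$ on $J$. By (\ref{NearGraph}), the error on $J$ is at most $2\delta'+Ce^{-(r-\beta)T}<e^{-T'}$. Since $p\le K+D$, the cost of this part of $w$ is at most $N(x,J,\rho T')\theta T+T$.

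\smallskip\noindent\emph{Step 4: the total cost.}
Summing over the cut points and the gaps, and using Lemma \ref{PsiLemma} (4), we obtain
\[
\cost(w)\le N(x,I,\rho T')\,\theta T+(Dr+2)(2+N_*/K)\,T .
\]
We have $N(x,I,\rho T')\le N_*$. By Lemma \ref{PsiLemma} (3), the first term is therefore at most the first term of (\ref{CostBound}) plus $N_*/\rho$. By the same lemma, the second term of (\ref{CostBound}) is at least $\eta(\gamma\theta T-1)N_*$. By the choice of $K$, this is at least $N_*/\rho+(Dr+2)TN_*/K$. So (\ref{CostBound}) holds with $C_*=2Dr+5$.
\end{proof}

\section{Slow vectors}\label{Slow}

\subsection{Construction of a H\"older extension}

The term $C_*T$ in (\ref{CostBound}) is paid in every block, and it will be the source of condition (\ref{summable}). When there are no slow vectors, a block with no peak or valley nearby requires no information at all.

\begin{prop}\label{HolderSuff}
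If $f$ has no slow vectors, then it has a H\"older symbolic extension.
\end{prop}
\begin{proof}
Let $\chi$ be as in (\ref{noSlow}), and let $T_0$ be large. Put $T_k=(1+\al/5)^kT_0$ and $t_k=\al T_k/4$. Let $n_0=1$, and let $n_{k+1}$ be the least power of two that is at least $T_k/\chi$.

The word $w_0(z,\{i\})$ names a point of a fixed finite net within $\frac12e^{-T_0}$ of $x_i(z)$. Now let $B$ be a $(k+1)$-block of $z$, let $x=x(z)$, and let $3B$ be the union of $B$ and its two neighbors. There is a set of $m(x,3B,t_k)$ sites that meets every $t_k$-peak and every $t_k$-valley contained in $3B$. Indeed, one repeatedly takes the leftmost right endpoint among the intervals not yet met. Call these sites \emph{marked}. For each marked site $i$, the word $w_{k+1}(z,B)$ gives the position of $i$ in $3B$ and names a point of a fixed net within $\frac12e^{-2T_k}$ of $x_i$. Thus
\[
\cost(w_{k+1}(z,B))\le CT_k\,m(x,3B,t_k).
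\]

Let $I$ be a $j$-block and let $k<j$. As $B$ runs over the $(k+1)$-blocks in $I$, the intervals $3B$ fall into three families of disjoint subintervals of $3I$. The numbers $t_k$ grow geometrically, so Lemma \ref{PeakLemma} gives
\[
\sum_{k<j}\sum_{B\subset I}\cost(w_{k+1}(z,B))\le C\sum_{k}T_k\,m(x,3I,t_k)\le C\int_0^\infty m(x,3I,t)\,dt\le C_3|I|
\]
for some constant $C_3$. Define $c_j(z,I)$ to be $C_3|I|$ minus the left-hand side. Then $c_j\ge0$, and (\ref{Budget}) holds with equality. Let $y$ be the map given by Proposition \ref{PackProp}, and put $R_k=3(n_1+\dots+n_k)$, with $R_0=0$.

\begin{claim}
If $y(z)$ and $y(z')$ agree on $[-R_k,R_k]$, then $|x_0(z)-x_0(z')|\le e^{-T_k}$.
\end{claim}

The claim is clear for $k=0$. Assume it for $k$, and suppose that $y(z)$ and $y(z')$ agree on $[-R_{k+1},R_{k+1}]$. Write $T=T_k$, $t=t_k$, $n=n_{k+1}$, $x=x(z)$ and $u=x(z')-x(z)$. The points $z$ and $z'$ have the same block $B=B_{k+1}(z)$ and the same word on it. By the inductive hypothesis, $|u_i|\le e^{-T}$ for $|i|\le3n$. Hence
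\begin{equation}\label{AlmostLinear}
|(L_xu)_i|\le Ce^{-(1+\al)T}\qquad\text{for } i\in3B .
\end{equation}
Call a site $i$ \emph{low} if $|u_i|\le e^{-(1+\al/2)T}$. The marked sites are low.

We first show that each neighbor $B'$ of $B$ contains a low site. Suppose not. Then $B'$ contains no marked site, so it is not a $t$-valley. With $Q$ as in (\ref{RightInv}), put $v=u-Q\Pi_{B'}L_xu$. For $i$ in $B'$ we have $v_i=DF(x_{i-1})v_{i-1}$, so $v|_{B'}$ is an orbit segment of $Df$ in $TM$. By (\ref{AlmostLinear}),
\[
|v_i-u_i|\le Ce^t\sqrt n\,e^{-(1+\al)T}\le\tfrac12e^{-(1+\al/2)T}.
\]
So $\frac12e^{-(1+\al/2)T}\le|v_i|\le2e^{-T}$ on $B'$. The ratio of these bounds is at most $4e^{T/2}\le e^{\chi(n-1)}$, which contradicts (\ref{noSlow}).

If $0$ is low, then we are done. Otherwise, let $J$ be the maximal interval that contains $0$ and has no low site. It lies in $3B$, together with the two low sites adjacent to it. It contains no marked site, so it is not a $t$-peak. The sequence $L_x\Pi_Ju$ differs from $\Pi_{J^+}L_xu$ only at the two ends of $J^+$, and there by at most $Ce^{-(1+\al/2)T}$. Therefore
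\[
|u_0|\le e^t|L_x\Pi_Ju|\le Ce^{\al T/4}e^{-(1+\al/2)T}\le e^{-(1+\al/5)T}.
\]
This proves the claim. Since $R_{k+1}\le CT_k$, Proposition \ref{PackProp} (2) gives a H\"older symbolic extension.
\end{proof}

\subsection{Lower bounds on the modulus}

If two adjacent words both determine the same real parameter, then they carry common information. The next lemma rests on the familiar fact that such information, measured per symbol, has a bounded sum over dyadic scales.

\begin{lem}\label{InfoLemma}
Let $\pi$ be a symbolic extension of $f$ with alphabet $\cA$. Let $\Gamma:[0,\delta]\to M$ be continuous, with $|f^i\Gamma(s)-f^i\Gamma(s')|\ge|s-s'|$ for all $s,s'$ and all $0\le i<2^p$. Then
\[
\sum_{j=2}^{p-1}2^{-j-1}\log^+\frac{\delta}{4\,\omega_\pi(2^{j-2})}\le\log|\cA| .
\]
\end{lem}
\begin{proof}
Let $s$ be uniformly distributed in $[0,\delta]$, and let $y(s)$ be a Borel choice of a point in $\pi^{-1}(\Gamma(s))$. For a dyadic subinterval $B$ of $[0,2^p)$, let $W_B$ be the random word $y(s)|_B$. Put
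\[
H_j=2^{-p}\sum_{|B|=2^j}H(W_B),
\]
so that $0\le H_j\le\log|\cA|$.

Fix $j$ with $2\le j<p$, and put $\epsilon=\omega_\pi(2^{j-2})$ and $\xi=\lfloor s/\epsilon\rfloor$. Then $H(\xi)\ge\log(\delta/\epsilon)$. If $|B|=2^j$, then $W_B$ determines $f^i\Gamma(s)$ to within $\epsilon$ for some $i$ in $B$. It therefore determines $s$ to within $\epsilon$, and so $H(\xi\mid W_B)\le\log2$. Let $B$ and $B'$ be the two halves of a dyadic interval of length $2^{j+1}$. We have
\[
H(W_B,W_{B'})\le H(\xi)+H(W_B\mid\xi)+H(W_{B'}\mid\xi).
\]
Since $H(W_B\mid\xi)=H(W_B)+H(\xi\mid W_B)-H(\xi)$, and likewise for $B'$, we obtain
\[
H(W_B)+H(W_{B'})-H(W_B,W_{B'})\ge H(\xi)-2\log2\ge\log\frac{\delta}{4\epsilon}.
\]
The left-hand side is also non-negative. Hence $H_j-H_{j+1}\ge2^{-j-1}\log^+(\delta/4\epsilon)$, and we sum over $j$.
\end{proof}

A slow vector need not be tangent to a useful family of true orbits. We obtain such a family by passing to a part of the orbit that is not a valley.

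\begin{prop}\label{HolderNec}
If $f$ has a H\"older symbolic extension, then it has no slow vectors.
\end{prop}
\begin{proof}
Suppose that $\omega_\pi(n)\le C_0e^{-cn}$, but that for every $\chi>0$ the inequality (\ref{noSlow}) fails for arbitrarily large $n$. Fix a small $\eta>0$ and an integer $K>2C_2/\eta$, and put $\chi=2^{-K}\eta$. There are an arbitrarily large $n'$, a full orbit $x$, and a non-zero vector at $x_0$ whose iterates $v_0,\dots,v_{n'}$ have lengths within a factor $e^{\chi n'}$ of one another.

Let $2^q\le n'<2^{q+1}$ and $I=[1,2^q]$. Consider the $K$ lengths $n=2^q,2^{q-1},\dots,2^{q-K+1}$, each of which satisfies $\chi n'\le\eta n$. If every subinterval of $I$ of length $n$ is an $\eta n$-valley, then
\[
\int_{\eta n/2}^{\eta n}m(x,I,t)\,dt\ge\eta|I|/2 .
\]
By Lemma \ref{PeakLemma}, this cannot happen for all $K$ lengths. After shifting time and rescaling the vector, we thus obtain an arbitrarily large $n=2^p$ such that $J=[1,n]$ is not an $\eta n$-valley and
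\[
1\le|v_i|\le e^{\eta n}\qquad\text{for }0\le i\le n .
\]
We regard $v$ as an element of $\ell^2(J^-)$. Then $\Pi_JL_xv=0$ and $|v|\le e^{2\eta n}$.

Let $Q$ be as in (\ref{RightInv}). For $u$ in $\ell^2(J^-)$, put
\[
R(u)=\bigl(F(x_{i-1}+u_{i-1})-F(x_{i-1})-DF(x_{i-1})u_{i-1}\bigr)_{i\in J}.
\]
The sequence $x+u$ is an orbit segment of $F$ on $[0,n]$ exactly when $\Pi_JL_xu=R(u)$. On the ball $|u|\le e^{-4\eta n/\al}$, the map $QR$ fixes $0$ and has Lipschitz constant at most $Ce^{-3\eta n}$. So for $0\le s\le\delta:=e^{-7\eta n/\al}$, the equation $u=sv+QR(u)$ has a unique solution $u(s)$ in this ball. It satisfies $|u(s)-u(s')|\le2|s-s'||v|$, and hence
\[
|u(s)-u(s')-(s-s')v|\le2Ce^{-\eta n}|s-s'|\le\tfrac12|s-s'| .
\]
Therefore $|u_i(s)-u_i(s')|\ge\frac12|s-s'|$ for $0\le i\le n$. The sequence $x+u(s)$ is an orbit segment of $F$, and $F$ maps a neighborhood of $M$ into $M$. It follows that $\Gamma(s)=x_1+u_1(2s)$, for $0\le s\le\delta/2$, is a curve in $M$ that satisfies the hypothesis of Lemma \ref{InfoLemma}.

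If $n$ is large and $64\eta n/(c\al)\le2^j<n$, then
\[
\log\frac{\delta}{8\,\omega_\pi(2^{j-2})}\ge c2^{j-2}-\frac{7\eta n}{\al}-\log(8C_0)\ge c2^{j-3}.
\]
Each such $j$ contributes at least $c/16$ to the sum in Lemma \ref{InfoLemma}. Thus
\[
\frac c{16}\Bigl(\log_2\frac{c\al}{64\eta}-1\Bigr)\le\log|\cA| ,
\]
which is false for small $\eta$.
\end{proof}

\section{Proofs of the main results}\label{Main}

\begin{thm}\label{ModThm}
Let $f$ be a $C^r$ surjection of a closed manifold, where $1<r\le\infty$. Let $\phi:\N\to[0,\infty)$ be non-decreasing, with $\sum_n\phi(n)/n^2<\infty$. Then $f$ has a symbolic extension $\pi:Y\to M$ such that $\omega_\pi(n)\le e^{-\phi(n)}$ for all $n\ge1$, and
\[
h(\nu)\le h(\pi\nu)+\frac{\Sigma^+(\pi\nu)}{r-1}
\]
for every invariant measure $\nu$ on $Y$. In particular, the extension is principal if $r=\infty$.
\end{thm}
\begin{proof}
\emph{Choice of scales.} Put $\Phi(n)=\phi(n)+\sqrt n$. The sum of $\Phi(2n)/n$ over the powers of two $n$ is finite. For $T>\Phi(2)$, let $n(T)$ be the least power of two with $\Phi(2n(T))\ge T$. Then $\Phi(n(T))<T$, and in particular $n(T)\le T^2$.

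Let $\rho_1<\rho_2<\cdots$ be positive numbers that tend to $r-1$. Apply Proposition \ref{RefineProp} with $\rho=\rho_j$ and $\eta=2^{-j}$, and call the resulting constants $\theta_j$, $\gamma_j$, $C_j^*$ and $T_j^*$. Increase $T_j^*$ so that $T_j^*>\Phi(2)+j$ and
\begin{equation}\label{Tail}
\frac{2C_j^*}{\theta_j}\sum_{n\ge n(T_j^*)}\frac{\Phi(2n)}n\le2^{-j},
\end{equation}
where $n$ runs over powers of two. Put $T_0=T_1^*$ and $j(0)=1$. Given $T_k$ and $j(k)$, put $T_{k+1}=(1+\theta_{j(k)})T_k$. Let $j(k+1)=j(k)+1$ if $T_{k+1}\ge T^*_{j(k)+1}$, and let $j(k+1)=j(k)$ otherwise. Then $T_k\ge T^*_{j(k)}$, and both $T_k$ and $j(k)$ tend to infinity. Finally, put $n_0=1$ and $n_{k+1}=n(T_k)$.

The numbers $T_k$ with $j(k)=j$ and $n_{k+1}=n$ form a geometric progression bounded by $\Phi(2n)$, so their sum is at most $2\Phi(2n)/\theta_j$. By (\ref{Tail}), the numbers
\[
\tau_k=\sum_{l\ge k}\frac{C^*_{j(l)}T_l}{n_{l+1}}
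\]
are finite and tend to $0$. Since $T_k\ge\sqrt{n_{k+1}}$, it also follows that $\sum_kn_k^{-1/2}<\infty$.

\smallskip\noindent\emph{The words.} We construct continuous rules $w_k$ and sequences $a^k(z)$ with $|x_i(z)-a^k_i(z)|<e^{-T_k}$ for all $i$. On each $k$-block, $a^k(z)$ will be determined by the words of levels at most $k$ inside that block.

Since $Z$ is zero-dimensional, there is a continuous rule $w_0$ naming a suitable point $a^0_i(z)$ of a finite net. Suppose that the levels up to $k$ have been defined, and let $B$ be a $(k+1)$-block of $z$. Apply Proposition \ref{RefineProp} with the parameters of index $j(k)$, and with $T=T_k$, $I=B$ and $a=a^k(z)|_B$. We obtain a word $w$ satisfying two strict inequalities. The sequence $a$ is locally constant in $z$, and $\Psi$ is continuous, so the same word works for all nearby $z$. By compactness and zero-dimensionality, we can therefore choose $w=w_{k+1}(z,B)$ as a continuous rule. Put $a^{k+1}(z)|_B=a'(a,w)$.

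\smallskip\noindent\emph{The reserves.} For a $k$-block $B$ of $z$, write $x=x(z)$ and $j=j(k)$, and define
\[
c_k(z,B)=\frac{\Psi(x,B,\rho_jT_k)}{\rho_j}+2^{-j}\Psi(x,B,\gamma_jT_k)+\bigl(2^{-j}C_1+\tau_k\bigr)|B| .
\]
This is a continuous and non-negative rule. Let $B$ be a $(k+1)$-block, and again let $j=j(k)$. By Lemma \ref{PsiLemma} (2) and (\ref{CostBound}),
\begin{multline*}
\sum_{B'\subset B}c_k(z,B')-\cost(w_{k+1}(z,B))\\
\ge\frac{\Psi(x,B,\rho_jT_{k+1})}{\rho_j}+2^{-j}\Psi(x,B,\gamma_jT_{k+1})+\bigl(2^{-j}C_1+\tau_{k+1}\bigr)|B| .
\end{multline*}
If $j(k+1)=j$, then the right-hand side equals $c_{k+1}(z,B)$. If $j(k+1)=j+1$, then it is at least $c_{k+1}(z,B)$. Indeed, by Lemma \ref{PsiLemma} (1), the first term does not increase when $\rho_j$ is replaced by $\rho_{j+1}$, and
\[
2^{-j-1}\Psi(x,B,\gamma_{j+1}T_{k+1})+2^{-j-1}C_1|B|\le2^{-j}C_1|B| .
\]
So (\ref{Budget}) holds, and Proposition \ref{PackProp} provides a map $y$.

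\smallskip\noindent\emph{The modulus.} Given $n\ge1$, choose $k$ with $n_k\le n<n_{k+1}$. The restriction of $y(z)$ to $[-n,n]$ determines $a_0^k(z)$, and $T_k>\Phi(n_{k+1})\ge\Phi(n)$. By Proposition \ref{PackProp} (2), we obtain a symbolic extension with
\[
\omega_\pi(n)\le2e^{-\Phi(n)}\le e^{-\phi(n)} .
\]

\smallskip\noindent\emph{The entropy.} Let $\nu$ be an invariant measure on $Y$, let $\mu=\pi\nu$, and let $\zeta$ be as in Proposition \ref{PackProp} (3). Fix $q$. Cut an interval $B$ into intervals of length $q$ and two shorter remainders, and average over the $q$ possible offsets. Lemma \ref{PsiLemma} gives
\[
\Psi(x,B,t)\le\frac1q\sum_{i\in B}\Psi(x,[i,i+q),t)+2C_1q .
\]
We apply this to $B_k(z)$ and use the invariance of $\zeta$. As $k\to\infty$, it follows that
\[
\frac1{n_k}\int c_k(z,B_k(z))\,d\zeta\le\frac1{q\rho_{j(k)}}\int\Psi\bigl((f^ix)_i,[0,q),\rho_{j(k)}T_k\bigr)\,d\mu(x)+o(1).
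\]
Let $k\to\infty$ and then $q\to\infty$. By Lemma \ref{ThoulessLemma}, the limit inferior in Proposition \ref{PackProp} (3) is at most $\Sigma^+(\mu)/(r-1)$.
\end{proof}

\begin{thm}\label{SharpThm}
Let $f$ be as in Theorem \ref{ModThm}. Suppose that there are a continuous curve $\Gamma:[0,\delta]\to M$ and $c>0$ such that $|f^i\Gamma(s)-f^i\Gamma(s')|\ge c|s-s'|$ for all $s,s'$ and all $i\ge0$. Let $\phi:\N\to[0,\infty)$ be non-decreasing. Then $f$ has a symbolic extension with $\omega_\pi\le e^{-\phi}$ if and only if $\sum_n\phi(n)/n^2<\infty$.
\end{thm}
\begin{proof}
Sufficiency is Theorem \ref{ModThm}. For necessity, reparametrize $\Gamma$ so that $c=1$, and let $p\to\infty$ in Lemma \ref{InfoLemma}. We get $\sum_j2^{-j}\phi(2^j)<\infty$, which is equivalent to the stated condition.
\end{proof}

\begin{rmk}
The hypothesis of Theorem \ref{SharpThm} holds for the identity of any manifold of positive dimension. It holds for any map with a smooth invariant circle on which the map is $C^1$ conjugate to a rotation, and for any toral automorphism with an eigenvalue of modulus one. It also holds for the time-one map of any smooth flow that has a non-empty compact invariant set without singularities: take $\Gamma$ to be a short piece of an orbit in that set.
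\end{rmk}

\begin{thm}\label{HolderThm}
Let $f$ be a $C^r$ surjection of a closed manifold, where $r>1$. Then $f$ has a H\"older symbolic extension if and only if it has no slow vectors.
\end{thm}
\begin{proof}
Combine Propositions \ref{HolderSuff} and \ref{HolderNec}.
\end{proof}

The statement of the first corollary does not involve symbolic dynamics, and the factor map in it need not be injective.

\begin{cor}
Let $f$ and $g$ be $C^r$ surjections of closed manifolds, with $r>1$, and suppose that $g$ is a factor of $f$ by a H\"older map. If $f$ has no slow vectors, then neither has $g$. In particular, the Lyapunov exponents of all ergodic measures of $g$ are then bounded away from zero.
\end{cor}
\begin{proof}
A H\"older symbolic extension of $f$, composed with the factor map, is a H\"older symbolic extension of $g$. A vector with finite Lyapunov exponent $\lambda$ can satisfy (\ref{noSlow}) for all large $n$ only if $|\lambda|\ge\chi$.
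\end{proof}

\begin{cor}
Let $f$ be a $C^r$ diffeomorphism of a closed manifold, with $r>1$. All $C^r$ diffeomorphisms in some $C^1$ neighborhood of $f$ have H\"older symbolic extensions if and only if $f$ satisfies Axiom A and has no cycles.
\end{cor}
\begin{proof}
Axiom A with no cycles is a $C^1$ open condition, and it is equivalent to hyperbolicity of the chain recurrent set. Assume it, and let $V$ be a small neighborhood of that set. Every orbit has a bounded number of points outside $V$. So every long orbit segment contains a stretch in $V$ of proportional length. By the invariant cone fields on $V$, a vector at the midpoint of this stretch grows exponentially, either forward or backward. Thus there are no slow vectors.

Conversely, suppose that $C^1$ diffeomorphisms arbitrarily close to $f$ have non-hyperbolic periodic points. Smoothing them while preserving the $1$-jet along the periodic orbit, we get smooth diffeomorphisms with the same property, and these have slow vectors. So the first condition of the corollary implies that all periodic points are hyperbolic throughout a $C^1$ neighborhood of $f$. By the theorem of Aoki and Hayashi \cite{Aoki,Hay}, this implies Axiom A with no cycles.
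\end{proof}

Our last corollary shows that H\"older extensions also exist well beyond uniform hyperbolicity. Let $f$ be a rational map of the Riemann sphere of degree at least two, with Julia set $\mathcal J$. By \cite{PRS}, the topological Collet--Eckmann condition is equivalent to each of the following.
\begin{itemize}
\item[(a)] There is $\lambda>1$ such that every periodic point in $\mathcal J$ of period $n$ has multiplier of modulus at least $\lambda^n$.
\item[(b)] There are $\lambda>1$ and $\epsilon>0$ such that, for all $z$ in $\mathcal J$ and $n\ge1$, every component of $f^{-n}(B(z,\epsilon))$ has diameter at most $\lambda^{-n}$.
\end{itemize}

\begin{cor}
A rational map of degree at least two has a H\"older symbolic extension if and only if it satisfies the topological Collet--Eckmann condition.
\end{cor}
\begin{proof}
Periodic points in $\mathcal J$ are not attracting, so (\ref{noSlow}) implies (a). Conversely, assume (a) and (b). Condition (a) excludes parabolic cycles. Condition (b) excludes rotation domains, because a disc inside such a domain and close to its boundary has preimages that do not shrink. So the Fatou set is a union of attracting basins.

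Let $\chi$ be small and $n$ large, and suppose that (\ref{noSlow}) fails for a vector at $z$. Put $k=\lfloor n/2\rfloor$. If $f^k(z)$ is at distance at least $\epsilon/2$ from $\mathcal J$, then the derivative decays at a uniform exponential rate after time $k$, which is a contradiction. So $f^k(z)$ is within $\epsilon/2$ of $\mathcal J$.

By conformality, $\|Df^j(f^iz)\|\le e^{\chi n}$ whenever $i+j\le n$. If $z'$ is within $e^{-3\chi n}$ of $z$, then Taylor's formula and induction on $i\le n$ give
\[
|f^i(z')-f^i(z)|\le e^{-2\chi n}+Cn\,e^{\chi n}e^{-4\chi n}\le2e^{-2\chi n}.
\]
Hence $f^k$ maps $B(z,e^{-3\chi n})$ into a ball of radius $\epsilon$ centered on $\mathcal J$. By (b), we get $e^{-3\chi n}\le\lambda^{-k}$, which is false for small $\chi$. Thus $f$ has no slow vectors, and Theorem \ref{HolderThm} applies.
\end{proof}

\begin{rmk}
Theorem \ref{ModThm} controls the entropy and the modulus at once, whereas Theorem \ref{HolderThm} controls only the modulus. We do not know whether every map without slow vectors has a H\"older symbolic extension that also satisfies (\ref{DNbound}).
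\end{rmk}

\end{document}
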